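# Generalized star height is at most two

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every regular language is described by an expression, using Boolean operations, concatenation and star, in which stars are nested at most two deep. The best previous bound was three. The main new tool is a theorem on sumsets: any family of relations that covers all pairs can be used to prescribe the pairwise sums of two families of subsets of a finite cyclic group, with no exceptional group element.

## 1. Introduction

How deeply must iteration be nested to evaluate products in a finite semigroup $S$? Simon's Factorization Forest Theorem [14] bounds the depth in terms of $S$ alone. Kufleitner [9] and Colcombet [3] obtained the bound $3|S|$, and the bound $3|S|-1$ is optimal for nontrivial groups [10]. For ordinary regular expressions the dependence on $S$ cannot be removed, since ordinary star height is unbounded [4].

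The generalized star-height problem [2] asks what happens when complement is allowed. A *generalized expression* is built from finite languages by union, complement, concatenation and star. Its *height* is the nesting depth of its stars. The height of a language is the least height of an expression for it.

**Previous results.** Schützenberger [13] characterized height zero. Height at most one is known for languages recognized by commutative groups (Henneman; see [12]), for those recognized by nilpotent groups of class two [12], and for some other families. No language of height greater than one is known. The first uniform bounds appeared in September 2026, in three preprints of OpenAI [11] proving the bounds 13, 4 and 3. To my knowledge, three is the best bound so far.

**Theorem 1.** *Every regular language has generalized star height at most two. The inner stars need only be applied to finite languages.*

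Any further improvement of this bound would show that height one always suffices. I do not decide whether it does.

The proof uses the following result, which may be of independent interest.

**Theorem 2.** *Let $X,Y$ be nonempty finite sets, let $\mathcal R$ be a family of subsets of $X\times Y$ whose union is $X\times Y$, and let $\mu\ge1$. There are an integer $N$ coprime to $\mu$ and sets $A_s,B_t\subseteq\mathbb Z/N$, for $s\in X$ and $t\in Y$, such that*
$$\{(s,t): n\in A_s+B_t\}\in\mathcal R\qquad\text{for every } n\in\mathbb Z/N .$$

**Method and credit.** The framework comes from [11]. A word is parsed into *episodes*, each acting by an affine map whose linear part is its monoid value. A star carries a state through an episode by the position at which it cuts that episode. I also take the following ideas from [11]:

- hiding one interval product by means of the local lemma;
- ending an episode at a marker or at a break of periodicity;
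- making marker searches depend on residues;
- decoding exceptional episodes from a set of cuts with distinct differences.

The height-three construction uses one level of stars for ordinary episodes, one for exceptional episodes, and one for counting inside periodic factors. Here the last two levels become one. This requires three new steps.

1. Theorem 2 replaces the clocks of [11], which fail for some total lengths. Being exceptional then becomes a local property. Theorem 2 also carries a state through a periodic factor of any length using pieces of bounded length.
2. The periodic pieces and the decoding pieces now lie under the same star, so they can be combined in unintended ways. We define episodes so that every unintended combination forces a non-exceptional episode to begin.
3. The same star, used under a complement, detects when this happens.

The only outside results needed are the Lovász local lemma and the theorem of Fine and Wilf.

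## 2. Tools

Fix a nonempty finite alphabet $\Sigma$ and a morphism $\varphi:\Sigma^*\to M$ to a finite monoid. It suffices to treat the languages $\varphi^{-1}(g)$. Put $\mu=|M|!$. For every $g\in M$, the element $g^\mu$ is idempotent, and $g^{n+\mu}=g^n$ for $n\ge|M|$.

Maps attached to consecutive factors of a word are composed in reading order. For a finite set $X$, the space $\mathbb F_2^X$ has basis $X$, and maps on $X$ are extended linearly.

All intervals consist of integers. For $x\in\Sigma^{\mathbb Z}$ write $x[a,b)=x_a\cdots x_{b-1}$. Call $x$ *$D$-periodic* if it has a period **at most** $D$. By [6], two $D$-periodic words that agree at $2D$ consecutive positions are equal. We use this fact without further comment.

**Lemma 3** ([11]). *Suppose each word $w$ of some language is assigned an affine map $T_w$ of a finite vector space. If all languages $L_{v,v'}=\{w:T_w(v)=v'\}$ have height at most $h$, then the same holds with $T_w$ replaced by its linear part.*

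*Proof.* The linear part sends $v$ to $v'$ exactly on $\bigcup_a(L_{0,a}\cap L_{v,v'+a})$. ∎

Call a language *thin* if it is contained in a finite union of sets $uv^*w$, where $u,v,w$ are words.

**Lemma 4.** *A thin regular language has height at most one.*

*Proof.* For regular $L$, the set $\{n:uv^nw\in L\}$ is ultimately periodic. So $L\cap uv^*w$ is a finite union of words and sets $uv^i(v^j)^*w$. ∎

The next lemma is a form of Krieger's marker lemma [8].

**Lemma 5.** *For each $D\ge1$ there are a radius $r$ and a rule for marking positions of words $x\in\Sigma^{\mathbb Z}$ such that:*

- *whether $t$ is marked depends only on the word $x[t-r,t+r]$;*
- *distinct marks are more than $D$ apart;*
- *if $[a-D,b+D]$ contains no mark, then $x$ agrees on $[a,b]$ with a $D$-periodic word.*

*In particular, $x$ has no marks if and only if it is $D$-periodic.*

*Proof.* List the words $v_1,\dots,v_n$ of length $2D+1$ that have no period at most $D$. At stage $i$, mark each position where $v_i$ starts, unless a position within distance $D$ was marked at an earlier stage. This rule is local. Two occurrences of $v_i$ start more than $D$ apart, which gives the second property.

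If $[a-D,b+D]$ has no mark, then $x[t,t+2D]$ extends to a $D$-periodic word for every $t\in[a,b]$. Consecutive extensions agree at $2D$ consecutive positions, so they all coincide. ∎

We use the local lemma in the following form.

**Lemma 6.** *Consider finitely many variables with values in a finite set $C$, some possibly preassigned, and finitely many requirements. Each requirement has a variable called its centre, and $k$ options. The options are pairwise disjoint sets of at most $\nu$ variables, containing neither the centre nor a preassigned variable. Each option prescribes values for its variables, possibly depending on the value of the centre.*

*Suppose each variable occurs in at most $\Delta$ requirements, and*
$$3(1+\nu k)\,\Delta\,(1-|C|^{-\nu})^k\le1 .$$
*Then some assignment satisfies an option of every requirement.*

*Proof.* Assign the free variables independently and uniformly. Conditioning on the centre shows that a requirement fails with probability at most $(1-|C|^{-\nu})^k$. It shares variables with at most $(1+\nu k)\Delta$ requirements, including itself. Apply the symmetric local lemma [1, 5]. ∎

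In our applications $C$ and $\nu$ are fixed and $\Delta=O(k)$. The inequality therefore holds for large $k$.

### Summaries

For a given $k$, a *summary* is a sequence
$$\omega=g_0\,i_1\,g_1\cdots i_n\,g_n,\qquad n\ge0,\quad g_0,\dots,g_n\in M,\quad 1\le i_1<\dots<i_n\le k .$$
Put $\pi(\omega)=g_0\cdots g_n$. Write $j\in\omega$ if $j$ is one of the indices $i_1,\dots,i_n$.

For $1\le j\le k$, let $\omega_{<j}$ be the prefix of $\omega$ ending with its last index below $j$. Let $\omega_{>j}$ be the suffix beginning with its first index above $j$. Each is empty if there is no such index. The part between them has the form $g$ or $g\,j\,g'$.

A *$j$-line* is the set of summaries with given $\omega_{<j}$ and $\omega_{>j}$. It has $\nu=|M|+|M|^2$ elements. Define $\mathcal N_j(\omega)$ as follows.

- If $j\in\omega$, it is the $j$-line through $\omega$.
- If $j\notin\omega$, it consists of $\omega$ and the members of that line which contain $j$.

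Let $M$ act linearly on the right on a finite vector space $V$. Call a function $\tau$ from summaries to $V$ *good* if, for every $\omega$ and every $v\in V$, there is a $j$ such that
$$\omega'\longmapsto v\,\pi(\omega')+\tau(\omega')\quad\text{is constant on }\mathcal N_j(\omega).$$

**Lemma 7.** *For large $k$, every $V$-valued function on at most $\nu$ summaries extends to a good function.*

*Proof.* First, a summary $\omega'\ne\omega$ lies in at most two of the sets $\mathcal N_j(\omega)$. Indeed, if the index sets of $\omega$ and $\omega'$ differ, they determine $j$. If they agree, then $j\in\omega$, and $j$ is adjacent to each monoid entry in which the two summaries differ.

Take the values of $\tau$ as variables. For each pair $(\omega,v)$ introduce a requirement with centre $\omega$. Its candidate options are the sets $\mathcal N_j(\omega)\setminus\{\omega\}$, with prescribed values
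$$\tau(\omega')=\tau(\omega)+v\pi(\omega)-v\pi(\omega').$$
At most $2\nu$ candidates contain a preassigned variable, and each candidate meets at most $\nu$ others. We can therefore keep $\lceil(k-2\nu)/(\nu+1)\rceil$ disjoint options. Each variable occurs in at most $|V|k\nu$ requirements. Apply Lemma 6. ∎

Restricting to summaries that contain every index gives the following statement from [11].

**Corollary 8.** *If $M$ acts linearly on a finite vector space $U$, there are $l$ and $\sigma:M^l\to U$ with the following property. For all $u\in U$ and $(g_1,\dots,g_l)\in M^l$, there is a $j$ such that $u\,g_1\cdots g_l+\sigma(g_1,\dots,g_l)$ is unchanged when $g_j$ is replaced by any element of $M$.*

## 3. Proof of Theorem 2

The notation of this section is local to it.

**Lemma 9.** *Let $\ell,p,p'$ be distinct primes greater than $20$. The group $\mathbb Z/\ell^2\times\mathbb Z/p\times\mathbb Z/p'$ has a colouring with six colours, and subsets $Q\subseteq P$, such that for every element $n$:*

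*(a) there is $b$ such that $n\in b+Q$ and $b+P$ is monochromatic;*

*(b) there is $b$ such that $n\in b+P$ and no element of $b+Q$ has the colour of $n$.*

*Proof.* Write $p=2h+1$ and put
$$Z=([0,h-1]\setminus\{3,4\})\cup\{h+4\}\subseteq\mathbb Z/p .$$
Sums of elements of $\{0,1,2\}\cup[5,h-1]$ cover $[0,2h-2]$. Adding $h+4$ to $h-5$ and to $h-4$ gives the other two residues. Thus $Z+Z=\mathbb Z/p$. Also $Z\cap(Z+h)=\emptyset$.

Let $c$ be the indicator function of $Z$. It has two properties.

1. *Every set $x-Z$ contains points of both $c$-values.* It meets $Z$ because $x\in Z+Z$. If it were contained in $Z$, it would equal $Z$. Then $Z-Z=Z+Z-x$ would contain $h$, a contradiction.
2. *For either value, $c$ takes that value on a whole translate of $Z$.* Use $Z$ and $Z+h$.

Define $Z'$ and $c'$ on $\mathbb Z/p'$ in the same way.

Write $\ell=2m+1$, $I=[0,m-1]$ and $J=[m,2m]$. Fix a proper 3-colouring $\kappa$ of the cycle $\mathbb Z/\ell$. Give $n=(i\ell+j,x,y)$ the colour
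$$(\kappa(i),c'(y))\ \text{ if } j\in I,\qquad (\kappa(i),c(x))\ \text{ if } j\in J .$$
We call $i$ the *block* of $n$. Put
$$P=(I\times\mathbb Z/p\times\{0\})\cup(J\times\{0\}\times\mathbb Z/p'),\qquad Q=(I\times Z\times\{0\})\cup(J\times\{0\}\times Z').$$

(a) If $j\in I$, take $b=(i\ell,x',y)$ with $x'\in x-Z$ and $c(x')=c'(y)$. If $j\in J$, take $b=(i\ell,x,y')$ with $y'\in y-Z'$ and $c'(y')=c(x)$.

(b) If $j\in I$, choose $y'$ so that $c'\neq c'(y)$ throughout $y'+Z'$, and take $b=(i\ell-m-1,x,y')$. Then $n-b\in P$. Each point of $b+Q$ lies either in block $i-1$, or in the $I$-part of block $i$ with third coordinate in $y'+Z'$.

If $j\in J$, choose $t\in\{m,m+1\}$ with $j-t\in I$. Choose $x'$ so that $c\ne c(x)$ throughout $x'+Z$, and take $b=(i\ell+t,x',y)$. Then $n-b\in P$. Each point of $b+Q$ lies in block $i+1$ or in the $J$-part of block $i$. Its second coordinate is in $x'+Z$, since $0\in Z$.

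In both cases $b+Q$ avoids the colour of $n$. ∎

*Proof of Theorem 2.* Regard $X$ as a subset of $\mathbb Z/m$ for a large prime $m$. Let $k$ be large. For each $(s,i)\in X\times[1,k]$ take a group $G_{s,i}$ from Lemma 9. Choose all the primes distinct and greater than $\mu$. Then
$$G=\mathbb Z/m\times\prod_{s,i}G_{s,i}$$
is cyclic of order coprime to $\mu$.

Colour $n\in G$ by $\chi(n)=(n_0,z)$, where $n_0$ is its first coordinate and $z$ lists the colours of its other coordinates. Let $A_s$ be the product set with factor $\{s\}$ in the first coordinate, $P$ in the coordinates $(s,i)$, and $Q$ in all the others.

We assign a relation $R(n_0,z)\in\mathcal R$ to each colour by Lemma 6. For each colour $(n_0,z)$ and each $(s,t)\in X\times Y$, introduce a requirement centred at that colour. Its $i$-th option consists of the $5|X|$ colours
$$(n_0-s+s',z'),\qquad s'\in X,\quad z'\text{ differing from }z\text{ exactly at }(s,i).$$
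For each of these it prescribes a relation containing $(s',t)$. The options are disjoint, and each variable occurs in $O(k)$ requirements. So an assignment satisfying all requirements exists. Define
$$B_t=\{b\in G:(s',t)\in R(\chi(b+a))\text{ for all }s'\in X\text{ and }a\in A_{s'}\}.$$

We claim that $n\in A_s+B_t$ if and only if $(s,t)\in R(\chi(n))$. The forward implication holds by definition.

Conversely, suppose $(s,t)\in R(\chi(n))$, and let $i$ be a satisfied option of the corresponding requirement. Put $b_0=n_0-s$. Choose coordinate $(s,i)$ of $b$ by Lemma 9(b), and the remaining coordinates by Lemma 9(a). Then $n-b\in A_s$.

Let $a\in A_{s'}$. The colour $\chi(b+a)$ has first entry $n_0-s+s'$. Its other entries agree with those of $\chi(n)$, except possibly at $(s,i)$. If they differ there, the satisfied option gives $(s',t)\in R(\chi(b+a))$. If they agree there, Lemma 9(b) forces $s'=s$, so $\chi(b+a)=\chi(n)$ and the same conclusion holds. Hence $b\in B_t$. ∎

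## 4. Episodes

### 4.1 Constants

All choices are made in the order listed.

**Data for the outer star.** Let $V=\mathbb F_2^M$, with $M$ acting by right multiplication. Fix $k$ from Lemma 7 and put $K=2k+2$.

A *descriptor* is a triple $\delta=(j,\lambda,g)$, where $1\le j\le k$, $\lambda$ has the form $\omega_{<j}$, and $g\in M\cup\{*\}$. A *profile* $\theta$ assigns to each descriptor a set of at most $\nu$ summaries.

Each good function $\tau$ defines a relation between pairs $(\delta,v)$ and pairs $(\theta,v')$, where $v,v'\in V$. They are related when $v\pi(\omega)+\tau(\omega)=v'$ for all $\omega\in\theta(\delta)$. By Lemma 7, these relations cover all pairs. Theorem 2 gives $N$ coprime to $\mu$, subsets of $\mathbb Z/N$, and good functions $\tau_n$ for $n\in\mathbb Z/N$, such that
$$n\in A_{\delta,v}+B_{\theta,v'}\iff v\pi(\omega)+\tau_n(\omega)=v'\ \text{ for all }\omega\in\theta(\delta).\tag{1}$$

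**Data for the inner star.** Let $U=\mathbb F_2^{V\times M}$, with $M$ acting on the second component of the basis elements. Fix $l$ and $\sigma$ from Corollary 8.

A *message* is a tuple $(j,u,g_1,\dots,g_{j-1})$ with $1\le j\le l$, $u\in U$ and $g_i\in M$. Give each message $6K+2$ numbers of the form $(K+1)2^i$. Use each number at most once, and give smaller numbers to messages with smaller $j$.

Let $\mathcal S$ be the set of numbers used. Choose $0=S_0<\dots<S_l=S$ so that the numbers of messages with first entry $j$ lie in $[S_{j-1},S_j]$. Note two properties:

- the differences $a-a'$ of distinct elements of $\mathcal S$ are all different;
- the intervals $[a,a+K]$, for $a\in\mathcal S$, are disjoint.

**Scales.** Whenever $D_i$ has been chosen, let $r_i$ be its radius from Lemma 5, and call the resulting marks *$i$-marks*.

Put $D_0=S+K$. Choose a prime $H>N+|M|+4D_0+2r_0$, and put
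$$W_1=2\mu(HN)^2,\qquad D_1=H(2W_1+H).$$
Choose a multiple $\Lambda$ of $4H$ with $\Lambda/4\ge W_1+r_1+(|M|+2)D_1$. Finally put
$$W_2=(k+1)\Lambda,\quad D_2=H(2W_2+H),\quad \Lambda'=2W_2+D_2+r_2,\quad R=\Lambda'+8D_2+r_2 .$$

### 4.2 Exceptional positions

Let $x\in\Sigma^{\mathbb Z}$, $s\in\mathbb Z$ and $i\in\{1,2\}$. The *$(i,s)$-marks* are the positions
$$t+(2W_i+H)\cdot\big((t-s)\bmod H\big),\qquad t\text{ an }i\text{-mark}.$$
They depend on $s$ only modulo $H$. Each mark is moved to the right by less than $D_i$. Thus the $(i,s)$-marks in $[a,b]$ are determined by the letters in $[a-D_i-r_i,\,b+r_i]$. Lemma 5 also gives:

> **(2)** If $[a,b)$ contains no $(i,s)$-mark, then $x$ agrees on $[a+D_i,\,b-2D_i]$ with a $D_i$-periodic word.

Call $s$ *exceptional* if one of the following $K$ conditions holds:

- for some $j\in[1,2k]$, a $(1,s)$-mark is within distance $W_1$ of $s+j\Lambda$;
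- a $(2,s)$-mark is within distance $W_2$ of $s+\Lambda'$;
- a $(2,s)$-mark is within distance $W_2$ of $s+\Lambda'+7D_2$.

Otherwise call $s$ *ordinary*.

**Lemma 10.**

*(a) Whether $s$ is exceptional depends only on the word $x[s+H,s+R)$. If this is a factor of a $D_0$-periodic word, then $s$ is ordinary.*

*(b) Among any $H$ consecutive positions, at most $K$ are exceptional.*

*Proof.* The first assertion follows from the choice of constants. A $D_0$-periodic word has no 1-marks or 2-marks, which gives the rest of (a).

For (b), let $0<|s-s'|<H$. An $(i,s)$-mark and an $(i,s')$-mark are at least $2W_i+H$ apart. If they come from the same $i$-mark, this holds because their residues differ. Otherwise it holds because $D_i=H(2W_i+H)$. Hence $s$ and $s'$ cannot satisfy the same one of the $K$ conditions. ∎

### 4.3 Ports

The inner star will cut periodic factors only at special positions. Let $y$ be $D_2$-periodic. A position $c$ is a *port* of $y$ if:

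- **(P1)** every position of $c-\mathcal S$ is ordinary in $y$;
- **(P2)** either $y$ is $D_0$-periodic, or $y$ has a 0-mark in $[c+r_0,\,c+r_0+K]$.

The set of ports is invariant under every period of $y$.

Every such $y$ has a port. If $y$ is $D_0$-periodic, every position is a port by Lemma 10(a). Otherwise $y$ has a 0-mark $t$, and the $K+1$ positions $c\in t-r_0-[0,K]$ satisfy (P2). Their sets $c-\mathcal S$ are disjoint and lie in one interval of $H$ positions. By Lemma 10(b), one of them satisfies (P1).

### 4.4 The end of an episode

For $x\in\Sigma^{\mathbb Z}$ and $s\in\mathbb Z$, define $F(s)$ by inspecting the interval $[s+\Lambda',\,s+\Lambda'+7D_2)$.

**Marker case.** If the interval contains a $(2,s)$-mark, let $t$ be the first one and put $F(s)=t+R$.

**Periodic case.** Otherwise, by (2), $x$ agrees on $[s+\Lambda'+D_2,\,s+\Lambda'+5D_2]$ with a unique $D_2$-periodic word $y$. The *break* $\beta$ is the first later position at which $x$ and $y$ differ. If there is no break, put $F(s)=\infty$. If there is one, proceed as follows.

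1. Let $\rho\ge0$ be least such that $y$ has a port congruent to $s+\rho$ modulo $H$.
2. Let $t\ge\beta+R$ be least such that $t\equiv s+\rho\pmod H$.
3. If $x$ agrees on $[t-2D_2,t)$ with a $D_2$-periodic word $y'$, let $F(s)$ be the first position in $[t,t+K]$ that is ordinary in $y'$. Such a position exists by Lemma 10(b). If there is no such $y'$, put $F(s)=t$.

These three steps are designed for Lemma 16.

We always have $F(s)\ge s+R$. A finite value of $F(s)$ is determined by the letters in $[s+2W_2,F(s))$.

An *episode* is a word $x[s,F(s))$ with $F(s)$ finite. The episodes form a prefix code $E$. An episode determines whether its starting position is exceptional. Let $E_0$ be the set of exceptional episodes. Changing the first $H$ letters of a word preserves membership in $E$ and in $E_0$.

The language $E$ is regular. An automaton stores the first $R$ letters, counts modulo $H\cdot D_2!$ until the break, and then stores boundedly many further letters.

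Every finite factor of a word $x[s,F(s))$, including the case $F(s)=\infty$, is a factor of a $D_2$-periodic word with a bounded prefix and suffix added. These factors therefore form a thin language.

### 4.5 The affine map of an episode

Place an episode $e$ at position $0$. For $1\le j\le k$, its *$j$-th cell* is $[j\Lambda,(j+1)\Lambda)$. The *anchor* of a cell is its first $(1,0)$-mark, if it has one.

Let $i_1<\dots<i_n$ be the cells with anchors. The anchors cut $e$ into factors with values $g_0,\dots,g_n$. Define
$$\omega(e)=g_0\,i_1\,g_1\cdots i_n\,g_n,\qquad T_e(v)=v\varphi(e)+\tau_{|e|\bmod N}(\omega(e)).$$
Note that $\pi(\omega(e))=\varphi(e)$. The episodes with a given summary form a regular language.

For $w\in E^*$, let $T_w$ be the composite of the maps of its episodes. Its linear part is $v\mapsto v\varphi(w)$.

## 5. Cutting ordinary episodes

**Proposition 11.** *There are finite languages $P_v$ and thin regular languages $Q_v$, for $v\in V$, such that:*

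*(a) every word $e\in P_vQ_{v'}$ is an episode with $T_e(v)=v'$;*

*(b) every $e\in E\setminus E_0$ belongs to $P_vQ_{T_e(v)}$, for every $v$.*

The *$j$-th window* is the set of multiples of $H$ in $j\Lambda+\Lambda/2+[0,W_1]$. Call a word $p$ *admissible* if $|p|$ lies in one of the windows $1,\dots,k$.

Suppose $|p|$ lies in window $j$. Then $p$ determines the anchors of the earlier cells. Hence it determines $\lambda=\omega(e)_{<j}$ for all episodes $e$ beginning with $p$. Let $\alpha$ be the last of these anchors, or $0$ if there is none. We give $p$ the descriptor $(j,\lambda,*)$, and possibly a second descriptor, defined next.

The *roots* of a periodic word $y$ of least period $d$ are the positions $t$ at which $y[t,t+d)$ is lexicographically least. They form one residue class modulo $d$. Suppose $p$ agrees in its last $2D_1$ positions with a $D_1$-periodic word $y$. Let $t$ be the last root of $y$ with $t\le|p|$. Then we also give $p$ the descriptor $(j,\lambda,\varphi(p[\alpha,t)))$.

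Say that a word $q$ *fits* a profile $\theta$ if, for every admissible $p$ and every descriptor $\delta$ of $p$,
$$pq\in E\quad\text{and}\quad\omega(pq)\in\theta(\delta).$$
There are finitely many admissible words, so the words fitting $\theta$ form a regular language. It is thin, because its words are suffixes of episodes.

**Lemma 12.** *Let $e\in E\setminus E_0$ and $1\le j\le k$. There are $\delta$ and $\theta$ with $\theta(\delta)=\mathcal N_j(\omega(e))$ and the following property. Every residue modulo $N$ is the residue of $|p|$ for some factorization $e=pq$ in which $p$ has descriptor $\delta$ and $q$ fits $\theta$.*

*Proof.* Extend $e$, placed at $0$, to $x\in\Sigma^{\mathbb Z}$. Let $e=pq$ with $c=|p|$ in window $j$. Replace $p$ by any admissible word $p'$, with length in window $j'$, keeping the positions of $q$ fixed. The word $p'q$ starts at $s=c-|p'|$, where
$$s\equiv0\pmod H,\qquad |s|\le W_2,\qquad |s-(j-j')\Lambda|\le W_1 .$$

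*The end does not change.* The rule for $F(s)$ reads only positions from $s+2W_2\ge c$ onwards. Since $0$ is ordinary, the search intervals for $s$ and for $0$ contain the same $(2,0)$-marks. This settles the marker case. In the periodic case, the two intervals defining $y$ overlap in at least $2D_2$ positions. They therefore give the same $y$ and the same break, and steps 1–3 depend on $s$ only modulo $H$. Thus $p'q\in E$.

*The later anchors do not change.* For $i>j'$, cell $i$ of $p'q$ is the interval $[(i+j-j')\Lambda,\,(i+j-j'+1)\Lambda)$ shifted by at most $W_1$. Its marks are determined by $q$. Since $0$ is ordinary, the shift does not change which $(1,0)$-marks it contains. Consequently $\omega(p'q)_{>j'}$ depends only on $e$, $j$ and $j'$. Denote it by $\eta_{j'}$. In particular, $\eta_j=\omega(e)_{>j}$.

For each descriptor $\delta'=(j',\lambda',g')$, let $\theta(\delta')$ be the $j'$-line determined by $\lambda'$ and $\eta_{j'}$. Every suffix $q$ starting in window $j$ fits $\theta$.

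If $j\in\omega(e)$, take $\delta=(j,\omega(e)_{<j},*)$. The window contains all residues modulo $N$, so we are done.

Now suppose $j\notin\omega(e)$. By (2), $x$ agrees on $[j\Lambda+D_1,\,(j+1)\Lambda-2D_1]$ with a word $y$ of least period $d\le D_1$. Let $t_0$ be the first root in that interval. For $c$ in window $j$, the second descriptor of $e[0,c)$ has last entry
$$\varphi(e[\alpha,t_0))\,\varphi(y[t_0,t_0+d))^{m(c)},\qquad m(c)=\lfloor(c-t_0)/d\rfloor\ge|M| .$$
This depends only on $m(c)\bmod\mu$. We claim that the window contains representatives of all residues modulo $N$ that share one value of $m(c)\bmod\mu$.

- If $d\le HN$, start from the first $N$ points of the window. Adding $HNd$ to $c$ preserves its residue modulo $N$ and adds $HN$ to $m(c)$. Since $HN$ is coprime to $\mu$, fewer than $\mu$ such steps give $m(c)\equiv0$. These steps stay inside the window.
- If $d>HN$, then $m$ is constant on some $HN$ consecutive integers among the first $2HN$ integers from the start of the window. The multiples of $H$ among them suffice.

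Let $\delta=(j,\omega(e)_{<j},g)$ be the common second descriptor at these cuts. Shrink $\theta(\delta)$ to $\mathcal N_j(\omega(e))$. It remains to check that the suffixes at these cuts still fit.

Let $c$ be one of these cuts, let $p'$ have descriptor $\delta$, and suppose $j\notin\omega(p'q)$. We must show $\omega(p'q)=\omega(e)$. By (2), $p'q$ agrees on $[c-2D_1,c+2D_1)$ with a $D_1$-periodic word. The first $2D_1$ letters of $q$ show that this word is $y$.

Let $t\le c$ be the last root of $y$. Let $\alpha'$ be the next anchor after $c$, or $|e|$ if there is none. In both summaries the entry between $\omega(e)_{<j}$ and $\eta_j$ equals $g\,\varphi(y[t,c))\,\varphi(e[c,\alpha'))$. So the summaries are equal. ∎

*Proof of Proposition 11.* Define
$$P_v=\{p: p\text{ has a descriptor }\delta\text{ with }|p|\bmod N\in A_{\delta,v}\},$$
$$Q_{v'}=\{q: q\text{ fits a profile }\theta\text{ with }|q|\bmod N\in B_{\theta,v'}\}.$$
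Part (a) follows from the definition of fitting and (1).

For (b), put $n=|e|\bmod N$ and $v'=T_e(v)$. Since $\tau_n$ is good, there is a $j$ such that $v\pi+\tau_n$ equals $v'$ throughout $\mathcal N_j(\omega(e))$. Take $\delta$ and $\theta$ from Lemma 12. By (1), $n=a+b$ with $a\in A_{\delta,v}$ and $b\in B_{\theta,v'}$. Use the factorization from Lemma 12 with $|p|\equiv a\pmod N$. ∎

## 6. Exceptional episodes need only one star

**Proposition 13.** *Each language $Y_{v,v'}=\{w\in E_0^*:T_w(v)=v'\}$ has an expression in which stars are applied only to finite languages.*

### 6.1 Blocks

Put $R_1=3R+3H$. A *block* is a product $e_1\cdots e_n$ of exceptional episodes with
$$|e_1\cdots e_{n-1}|<R_1\le|e_1\cdots e_n| .$$
The blocks form a prefix code $\mathcal B$. We have $E_0^*=\mathcal B^*C$, where $C$ is the finite set of words in $E_0^*$ shorter than $R_1$.

Choose a multiple $L\ge R_1$ of $HN\mu\cdot D_2!$. A *loop* is a word $z=y[c,c+L)$, where $c$ is a port of a $D_2$-periodic word $y$. There are finitely many loops, and $\varphi(z)$ is idempotent for each of them.

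Place a block at $0$, and let its last episode start at $s<R_1$. Suppose this episode is in the periodic case, with data $y,\beta,\rho$. Let $c_0$ be the first port of $y$ satisfying
$$c_0\ge R_1+R,\qquad c_0\equiv s+\rho\pmod H .$$
Then $c_0<R_1+R+HD_2$. Call the block *long* if $\beta\ge c_0+L$. In that case its *head* is its prefix $h$ of length $c_0+L$. The head ends with the loop $z=y[c_0,c_0+L)$.

All other blocks are *short*. There are finitely many short blocks and finitely many heads. We call these words *openers*. Every opener has length at least $R_1$. Changing its first $S$ letters gives an opener of the same kind.

A long block has the form $hz^nf$, where $n\ge0$ and the break occurs in the first $L$ letters of $f$. Call $f$ a *foot of $z$*. Feet have bounded length.

A foot starts at a position congruent to $s+\rho$ modulo $H$. Hence the end rule, applied from that position, depends only on $z$ and the following letters. It follows that the long blocks are exactly the words $hz^nf$ in which $h$ is a head, $z$ is its loop, $n\ge0$, and $f$ is a foot of $z$.

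The map $T_{hz^nf}$ does not depend on $n$. Indeed, $N$ divides $|z|$, the value $\varphi(z)$ is idempotent, and all anchors precede the copy of $z$ that ends $h$.

### 6.2 A second affine map

For a block $b$, the map $T_b$ depends on the first $S$ letters only through their value under $\varphi$. Define $\psi_b:V\times M\to V\times M$ by
$$\psi_b(v,g)=(T_{b'}(v),1),$$
where $b'$ is obtained from $b$ by replacing its first $S$ letters with a word of length $S$ and value $g$. If there is no such word, put $\psi_b(v,g)=(v,1)$. Extend $\psi_b$ linearly to $U$. This map does not depend on the first $S$ letters of $b$, and $\psi_{hz^nf}=\psi_{hf}$.

For a word $w$ of length at least $S$, put $g_i=\varphi(w[S_{i-1},S_i))$ and
$$O_w(u)=u\,g_1\cdots g_l+\sigma(g_1,\dots,g_l).$$

Let $\bar U$ be the space of $U$-valued tuples indexed by all feet. For a head $h$ with loop $z$, define $\Psi_h:U\to\bar U$ by setting $\Psi_h(u)_f=\psi_{hf}(u)$ when $f$ is a foot of $z$, and $\Psi_h(u)_f=0$ otherwise.

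Apply Theorem 2 to the graphs of the translations of $\bar U$. We obtain $N'$, subsets of $\mathbb Z/N'$, and a function $\gamma:\mathbb Z/N'\to\bar U$ such that
$$n\in A'_{\xi}+B'_{\xi'}\iff\xi'=\xi+\gamma(n).\tag{3}$$

Define an affine map $\Theta_b$ of $U$ by
$$\Theta_b(u)=\begin{cases}\psi_b(O_b(u))&\text{if $b$ is short},\\[2pt] \psi_b(O_b(u))+\gamma(n)_f&\text{if $b=hz^nf$ is long}.\end{cases}$$
Extend this to $w\in\mathcal B^*$ by composition. By construction:

> **(4)** The linear part of $\Theta_w$ sends the basis vector $(v,1)$ to the basis vector $(T_w(v),1)$.

### 6.3 Clear positions

For a position $c$ of $x\in\Sigma^{\mathbb Z}$, let $\beta_c$ be the supremum of those $\beta$ for which $x[c,\beta)$ is a factor of a $D_0$-periodic word. If $c-a$ is exceptional for some $a\in\mathcal S$, then $\beta_c<c+R$ by Lemma 10(a).

Call $c$ *clear with offset* $a\in\mathcal S$ if:

- **(C1)** $c-a$ is exceptional, and all other positions of $c-\mathcal S$ are ordinary;
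- **(C2)** there is no 0-mark in $[c+r_0,\,c+r_0+K]$;
- **(C3)** for every $\beta\in[c,c+H]\cup\{\beta_c\}$, each position $t\in[\beta+R,\,\beta+R+H+K]$ with $(t-c)\bmod H\in[0,K]$ is ordinary.

By Lemma 10(a), this property depends only on $a$ and the word $x[c,c+3R+2H)$.

**Lemma 14.** *If $0$ is exceptional, then all but at most $6K+1$ positions $a\in\mathcal S$ are clear with offset $a$.*

*Proof.* If (C1) fails at $a$, then $a-a'$ is exceptional for some $a'\ne a$ in $\mathcal S$. There are at most $K$ exceptional positions in $[-S,S]$, and each arises from at most one such pair. So (C1) fails at most $K$ times.

The interval $[r_0,r_0+S+K]$ contains at most one 0-mark. So (C2) fails at most once.

For (C3), consider those $a$ with $\beta_a>a+H$. Their periodic stretches all contain $[S,H)$, which has at least $2D_0$ positions. Hence they share one value $\beta^*=\beta_a$. All positions tested in (C3) therefore lie in
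$$[R,\,R+S+2H+K]\quad\text{or}\quad[\beta^*+R,\,\beta^*+R+H+K].$$
These intervals contain at most $5K$ exceptional positions. Each such position $t$ satisfies $(t-a)\bmod H\in[0,K]$ for at most one $a\in\mathcal S$. So (C3) fails at most $5K$ times. ∎

In particular, in every opener, each message has a clear position among its $6K+2$ numbers.

### 6.4 The pieces

For $u\in U$, let $I_u$ consist of the words $p$ such that $|p|\in\mathcal S$ belongs to a message $(j,u,g_1,\dots,g_{j-1})$, and $\varphi(p[S_{i-1},S_i))=g_i$ for all $i<j$.

A *reader* is a word $q$ such that $pq$ is an opener for some $p$, and the position $a=|p|\in\mathcal S$ is clear with offset $a$.

Every reader has length at least $3R+2H$. By (C1) it determines $a$, and hence a message $(j,u,g_1,\dots,g_{j-1})$. It also determines the products $g_{j+1},\dots,g_l$ of the opener. Say that $q$ *outputs* $u'$ if
$$u\,g_1\cdots g_l+\sigma(g_1,\dots,g_l)=u'\qquad\text{for every choice of }g_j\in M .$$

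Two facts follow.

- **(R1)** If $p\in I_u$, the reader $q$ outputs $u'$, and the starting position of $pq$ is exceptional, then $pq$ is an opener with $O_{pq}(u)=u'$. This holds because (C1) forces $|p|$ to be the offset of $q$.
- **(R2)** For every opener $w$ and every $u$, there is a factorization $w=pq$ with $p\in I_u$ and $q$ a reader that outputs $O_w(u)$. Choose $j$ by Corollary 8, and then a clear position for the resulting message by Lemma 14.

A reader determines its opener except for some of the first $S$ letters. So it determines the kind of that opener and the associated map $\psi_b$ or $\Psi_h$.

We define finite languages $J$ and $G_u$, for $u\in U$. Their members are called *pieces*.

1. If a reader $q$ of a short block $b$ outputs $u'$, put $q$ in $G_{\psi_b(u')}$.
2. Suppose a reader $q$ of a head $h$, with loop $z$, outputs $u'$. Write $\xi=\Psi_h(u')$.
   - (a) For $0\le n<2N'$ and each foot $f$ of $z$, put $qz^nf$ in $G_{(\xi+\gamma(n))_f}$.
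   - (b) For $0\le i<N'$ with $i\in A'_\xi$, put $qz^i$ in $J$.
3. For each loop $z$, put $z^{N'}$ in $J$.
4. For each loop $z$, foot $f$ of $z$, tuple $\xi'\in\bar U$, and $1\le j\le N'$ with $j\bmod N'\in B'_{\xi'}$, put $z^jf$ in $G_{\xi'_f}$.

Every piece begins with a reader or a loop.

**Lemma 15.** *Every block $b$ belongs to $I_uJ^*G_{\Theta_b(u)}$, for every $u\in U$.*

*Proof.* Factor its opener by (R2). If $b$ is short, or if $b=hz^nf$ with $n<2N'$, use a piece of type 1 or 2(a).

Otherwise put $\xi=\Psi_h(O_h(u))$ and $\xi'=\xi+\gamma(n)$. By (3), we can write $n=i+mN'+j$ with $m\ge0$ and with $i,j$ as in types 2(b) and 4. Use those two pieces, with $m$ pieces of type 3 between them. ∎

### 6.5 Excluding unintended combinations

Let $\mathcal O$ be the finite set of words of length $R$ whose starting position is ordinary. Call a word *clean* if it has no prefix in $E_0^*\mathcal O$.

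Words in $E_0^*$ are clean, because $E$ is a prefix code and episodes have length at least $R$. Prefixes of clean words are clean. Removing an initial block from a clean word leaves a clean word.

**Lemma 16.** *If $w\in I_uJ^*G_{u''}$ is clean, then $w$ is a block and $\Theta_w(u)=u''$.*

*Proof.* Fix a factorization of $w$ into $p\in I_u$ followed by pieces. Extend $w$, placed at $0$, to $x\in\Sigma^{\mathbb Z}$. Since $|w|\ge R$ and $w$ is clean, position $0$ is exceptional.

Suppose the first piece has type 3 or 4. Then $x$ agrees on $[|p|,|p|+L)$ with a periodic word having a port at $|p|\in\mathcal S$. By (P1) and Lemma 10(a), position $0$ is ordinary, a contradiction.

The first piece therefore begins with a reader $q$, and (R1) applies. If the piece has type 1 or 2(a), we are done. Otherwise $pq=h$ is a head, and the piece is $qz^i$ with $i\in A'_\xi$ and $\xi=\Psi_h(O_h(u))$. Let $s,y,\rho$ be the data of the episode in which $h$ ends.

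**Claim.** *If the factors read so far form $hz^m$, then the next piece has type 3 or 4 and uses the same loop $z$.*

Put $c=|hz^m|$. This is a port of $y$, and $c\equiv s+\rho\pmod H$. The break $\beta$, if it exists, satisfies $\beta\ge c$.

The next piece has length at least $3R+2H$. Thus $\beta\le c+R$ implies $F(s)+R\le|w|$. In that event $w[0,F(s))\in E_0^*$, and $w$ is clean. We conclude:

> **(5)** If $\beta\le c+R$, then $F(s)$ is exceptional in $x$.

*Suppose the next piece begins with a loop $z'\ne z$.* Then $x$ agrees on $[c,c+L)$ with a $D_2$-periodic word $y'\ne y$. Hence $\beta<c+2D_2\le c+R$. Step 3 of the end rule uses this word $y'$, so $F(s)$ is ordinary in $y'$. Since $[F(s),F(s)+R)\subseteq[c,c+L)$, it is ordinary in $x$ as well. This contradicts (5).

*Suppose the next piece begins with a reader.* Then $c$ is clear in $x$. There are two cases.

- If $y$ is not $D_0$-periodic, then by (P2) it has a 0-mark in $[c+r_0,c+r_0+K]$. By (C2), $x$ has none there. Hence $\beta\le c+2r_0+K\le c+H$.
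- If $y$ is $D_0$-periodic, then either $\beta<c+2D_0\le c+H$, or $\beta=\beta_c$.

In both cases $\beta\in[c,c+H]\cup\{\beta_c\}$, so $\beta\le c+R$. Steps 2 and 3 of the end rule give
$$F(s)\in[\beta+R,\,\beta+R+H+K],\qquad (F(s)-c)\bmod H\in[0,K].$$
By (C3), $F(s)$ is ordinary. This again contradicts (5), and the claim follows.

By the claim, the remaining pieces are copies of $z^{N'}$, followed by one piece $z^jf$. For that last piece there is $\xi'$ with $j\bmod N'\in B'_{\xi'}$ and $\xi'_f=u''$. Thus $w=hz^nf$ is a block with $n\equiv i+j\pmod{N'}$. By (3), $\xi'=\xi+\gamma(n)$, so $u''=\Theta_w(u)$. ∎

### 6.6 Proof of Proposition 13

Define
$$Z_{u,u'}=I_u\Big(J\cup\bigcup_{a\in U}G_aI_a\Big)^*G_{u'},\qquad Z=\{\varepsilon\}\cup\bigcup_{u,u'}Z_{u,u'} .$$
The starred language is finite. The language $Z_{u,u'}$ is the union of all products
$$(I_{u_0}J^*G_{u_1})(I_{u_1}J^*G_{u_2})\cdots(I_{u_{n-1}}J^*G_{u_n}),\qquad n\ge1,\ u_0=u,\ u_n=u' .$$
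Apply Lemma 15, and apply Lemma 16 to the factors from left to right. This gives
$$\{w\in Z_{u,u'}:w\text{ is clean}\}=\{w\in\mathcal B^+:\Theta_w(u)=u'\}.\tag{6}$$

It remains to express cleanliness. We claim that
$$\{w:w\text{ is not clean}\}=Z\,C\,\mathcal O\,\Sigma^* .\tag{7}$$
The left side equals $\mathcal B^*C\mathcal O\Sigma^*$, and $\mathcal B^*\subseteq Z$. This proves one inclusion. Conversely, suppose a clean word belonged to the right side. Its prefix in $Z$ would be clean, and hence would lie in $\mathcal B^*$ by (6). The word would then have a prefix in $E_0^*\mathcal O$, a contradiction.

Since $\Sigma^*$ is the complement of $\emptyset$, equations (6) and (7) express the languages $\{w\in\mathcal B^*:\Theta_w(u)=u'\}$ using only the star of a finite language. Here we add $\varepsilon$ when $u=u'$.

By (4) and the formula in Lemma 3, the same is true of the languages $\{w\in\mathcal B^*:T_w(v)=v'\}$. Finally, $E_0^*=\mathcal B^*C$ with $C$ finite. So $Y_{v,v'}$ is a finite union of these languages, each followed by a single word. ∎

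## 7. Proof of Theorem 1

For $v,v'\in V$, the language $\{w\in E^*:T_w(v)=v'\}$ equals
$$Y_{v,v'}\ \cup\ \Big(\bigcup_{a}Y_{v,a}P_a\Big)\Big(\bigcup_{a,b}Q_aY_{a,b}P_b\Big)^*\Big(\bigcup_{b}Q_bY_{b,v'}\Big),\tag{8}$$
where $a$ and $b$ range over $V$. This is the split identity of [11].

To verify it, first take a word in (8), and pair each factor from some $P_a$ with the following factor from some $Q_b$. By Proposition 11(a), each pair is an episode sending $a$ to $b$. So the word lies in $E^*$ and sends $v$ to $v'$. Conversely, given $w\in E^*$, follow the computation from $v$. Cut each ordinary episode by Proposition 11(b), and collect the intervening exceptional episodes into factors from the languages $Y_{a,b}$.

The languages $P_a$, $Q_a$ and $Y_{a,b}$ have height at most one, by Lemma 4 and Propositions 11 and 13. Hence (8) has height at most two.

The linear part of $T_w$ sends the basis vector $1\in M$ to the basis vector $\varphi(w)$. By Lemma 3, each language $E^*\cap\varphi^{-1}(g)$ has height at most two.

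Let $E'$ be the set of words with no prefix in $E$. It is regular, and it is thin by Section 4.4. Since $\Sigma^*=E^*E'$,
$$\varphi^{-1}(g)=\bigcup_{g_1g_2=g}\big(E^*\cap\varphi^{-1}(g_1)\big)\big(E'\cap\varphi^{-1}(g_2)\big).$$
This has height at most two. Every inner star comes from Lemma 4 or Proposition 13, and so is applied to a finite language. ∎

Every choice in the proof can be made by finite search, so the expression is computable from an automaton. Height zero is decidable [7, 13]. The generalized star height of a regular language is therefore computable up to an additive error of one. Whether the value two occurs remains open.

## References

1. N. Alon and J. H. Spencer, *The Probabilistic Method*, Wiley, Chapter 5.
2. J. A. Brzozowski, Open problems about regular languages, in *Formal Language Theory: Perspectives and Open Problems*, Academic Press, 1980, 23–47.
3. T. Colcombet, Factorisation forests for infinite words, *FCT 2007*, LNCS 4639, 226–237.
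4. L. C. Eggan, Transition graphs and the star-height of regular events, *Michigan Math. J.* 10 (1963), 385–397.
5. P. Erdős and L. Lovász, Problems and results on 3-chromatic hypergraphs and some related questions, in *Infinite and Finite Sets*, North-Holland, 1975, 609–627.
6. N. J. Fine and H. S. Wilf, Uniqueness theorems for periodic functions, *Proc. Amer. Math. Soc.* 16 (1965), 109–114.
7. R. McNaughton and S. Papert, *Counter-free Automata*, MIT Press, 1971.
8. W. Krieger, On the subsystems of topological Markov chains, *Ergodic Theory Dynam. Systems* 2 (1982), 195–202.
9. M. Kufleitner, A proof of the Factorization Forest Theorem, arXiv:0710.5130, 2007.
10. M. Kufleitner, The height of factorization forests, *MFCS 2008*, LNCS 5162, 443–454.
11. OpenAI, *Finite Monoid Computations and a Uniform Generalized Star-Height Bound*; *Generalized Star Height at Most Four*; *Generalized Star Height at Most Three*. Preprints dated 25 September 2026, github.com/openai/math, result 134.
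12. J.-É. Pin, H. Straubing and D. Thérien, Some results on the generalized star-height problem, *Inform. and Comput.* 101 (1992), 219–250.
13. M. P. Schützenberger, On finite monoids having only trivial subgroups, *Inform. and Control* 8 (1965), 190–194.
14. I. Simon, Factorization forests of finite height, *Theoret. Comput. Sci.* 72 (1990), 65–94.
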